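\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\rankpsd}{\textup{rank}_{\textup{psd}}\,}
\newcommand{\rankplus}{\textup{rank}_{+}\,}
\newcommand{\rankstar}{\textup{rank}_{*}\,}
\newcommand{\conv}{\textup{conv}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Sharp Worst-Case Bounds for the Ranks of Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every convex polygon with $v$ vertices has positive semidefinite (psd) rank $O(v^{1/4})$ and nonnegative rank $O(v^{1/2})$. Both bounds are optimal up to a constant factor, and the best previous bound for either rank was $O(v^{2/3})$. The first matches the lower bound of Gouveia, Robinson and Thomas for generic polygons, and the second proves the planar case of a conjecture of Kwan, Sauermann and Zhao. The same bounds hold for nonnegative matrices of rank three with $v$ rows. We also show that the least psd rank of a generic $n$-dimensional polytope with $v$ vertices is $\Theta(n+(nv)^{1/4})$ for all $n\ge 2$ and $v>n$.
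\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a matrix with nonnegative entries. Its \emph{nonnegative rank}, $\rankplus(M)$, is the least number of nonnegative rank one matrices that sum to $M$. Its \emph{positive semidefinite (psd) rank}, $\rankpsd(M)$, is the least $k$ for which one can assign real psd matrices of size $k\times k$ to the rows and to the columns so that $M_{ij}$ is the trace inner product of the matrices assigned to row $i$ and column $j$ \cite{FMPTW,GPT}. A \emph{slack matrix} of a polytope $P$ has a row for each vertex and a column for each facet, and records the value at the vertex of a nonnegative affine function defining the facet. The two ranks of this matrix are called the nonnegative rank and the psd rank of $P$.

These numbers measure how compactly $P$ can be described for optimization. By a theorem of Yannakakis \cite{Yannakakis}, $\rankplus(P)$ is the least number of facets of a polytope that projects onto $P$, also known as the extension complexity of $P$. Likewise, $\rankpsd(P)$ is the least $k$ such that $P$ is a projection of an affine slice of the cone of $k\times k$ psd matrices \cite{FMPTW,GPT}. We refer to \cite{FGPRT} for a survey.

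The worst-case behavior of both ranks has been open already in the plane. Call a polytope \emph{generic} if its vertex coordinates are algebraically independent over $\QQ$. Fiorini, Rothvo{\ss} and Tiwary \cite{FRT} showed that a generic $v$-gon has nonnegative rank at least $\sqrt{2v}$. Gouveia, Robinson and Thomas \cite[Theorem~2.1]{GRT} showed that a generic $n$-dimensional polytope with $v$ vertices has psd rank at least $(nv)^{1/4}$, and they also proved that no $v$-gon has psd rank above $4\lceil v/6\rceil$. Shitov bounded the nonnegative rank of a $v$-gon first by $\lceil 6v/7\rceil$ \cite{Shitov1} and later by $147v^{2/3}$ \cite{Shitov2}. To our knowledge, the latter is also the best bound known for the psd rank of all $v$-gons when $v$ is large. Kwan, Sauermann and Zhao \cite{KSZ} obtained nonnegative rank $O(\sqrt v)$ for polygons inscribed in a circle and for random polytopes of fixed dimension, and conjectured this bound for all polytopes of fixed dimension. Recently Black, Hertrich, Kober and Loho \cite{BHKL} proved the bound $O(\sqrt v)$ for the virtual extension complexity of polygons, a relaxation that allows Minkowski differences, while leaving the conjecture itself open.

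In this paper we close both gaps. We show that every $v$-gon $P$ satisfies
\[
\rankpsd(P)=O(v^{1/4})\qquad\text{and}\qquad \rankplus(P)=O(v^{1/2}),
\]
so that every generic $v$-gon has psd rank $\Theta(v^{1/4})$ and nonnegative rank $\Theta(v^{1/2})$. Section~2 contains the geometric input. Among any disjoint arcs of a polygon we find a constant fraction, together with a rank one matrix that lies above the slack matrix within each arc and below it between different arcs. In Section~3 we insert this into the scheme of \cite{KSZ} and obtain the bound on nonnegative rank (Theorem~\ref{thm:lp}). In Section~4 we apply it on a bounded number of scales and combine it with a square root saving that is available for psd factorizations, which gives the bound on psd rank (Theorem~\ref{thm:psd}). Finally, in Section~5 we prove that the lower bound of \cite{GRT}, together with the dimension bound $n+1$, is optimal up to an absolute constant in every dimension (Theorem~\ref{thm:generic}).

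All polygons are convex, $[k]=\{1,\ldots,k\}$, and $\circ$ is the entrywise product. A bound on either rank of a matrix includes the assertion that the matrix is nonnegative. We use the following standard facts freely (see \cite{FGPRT}). The psd rank is at most the nonnegative rank, which is at most the number of distinct rows. Both ranks are subadditive, so they can be bounded by cutting a matrix into submatrices. Both are submultiplicative under $\circ$, and neither increases under transposition or under multiplication by a nonnegative matrix. A matrix of the form $((s_i-t_j)^2)$ has psd rank at most two. We also note that
\begin{equation}\label{eq:two}
\rankplus(x_iy_j-x_i'y_j')\le 2\qquad\text{if }0\le x_i'\le x_i\text{ and }0\le y_j'\le y_j,
\end{equation}
since the entries equal $(x_i-x_i')y_j+x_i'(y_j-y_j')$.

\section{Separating the Arcs of a Convex Chain}

A \emph{chain} is the graph of a convex piecewise linear function, with vertices $p_0,\ldots,p_m$ from left to right and edges $e_j=[p_{j-1},p_j]$ of strictly increasing slopes. Let $\ell_j(x)$ be the signed height of a point $x\in\RR^2$ above the line through $e_j$. The slack matrix of the chain is $S_{ij}=\ell_j(p_i)$, for $i,j\in[m]$.

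We place the edges and vertices at distinct points of a real line, in the order $e_1,p_1,\ldots,e_m,p_m$. In this section $i,k$ denote vertices, $j,l$ denote edges, and inequalities between them refer to this order. All other points of the line are called \emph{cuts}. An \emph{arc of length $s$} is a set $\{e_{a+1},p_{a+1},\ldots,e_{a+s},p_{a+s}\}$.

Let $h_l>0$ be the horizontal length of the edge $l$, and let $w_k>0$ be the increase in slope at the vertex $k$ (an arbitrary positive number at $p_m$). For $x<y$ put
\begin{align*}
W(x,y)&=\sum_{x<k<y}w_k, & A(x,y)&=\sum_{x<k<l<y}w_kh_l,\\
H(x,y)&=\sum_{x<l<y}h_l, & B(x,y)&=\sum_{x<l<k<y}h_lw_k .
\end{align*}
Then $A+B=WH$. Adding up differences of slopes, edge by edge, gives
\begin{equation}\label{eq:slack}
S_{ij}=A(j,i)\ \text{ if } j<i,\qquad S_{ij}=B(i,j)\ \text{ if } i<j .
\end{equation}
For a cut $z$ between $x$ and $y$ we have
\begin{equation}\label{eq:split}
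\begin{aligned}
A(x,y)&=A(x,z)+W(x,z)H(z,y)+A(z,y),\\
B(x,y)&=B(x,z)+H(x,z)W(z,y)+B(z,y).
\end{aligned}
\end{equation}

\begin{definition}
Let $\alpha_i$ and $\beta_j$ be positive numbers attached to vertices and edges. The pair $(\alpha,\beta)$ \emph{dominates} an arc $I$ if $S_{ij}\le\alpha_i\beta_j$ for all $i,j\in I$. It \emph{$\Lambda$-separates} a family of disjoint arcs if it dominates each of them and, for any two distinct arcs $I,I'$ of the family,
\[
\rankplus\,(S_{ij}-\Lambda\alpha_i\beta_j)_{i\in I,\,j\in I'}\le 5 .
\]
\end{definition}

The next proposition is the main geometric step. It makes no assumption on the lengths or the angles of the chain.

\begin{proposition}\label{prop:separate}
There is an absolute constant $\delta_0>0$ such that every family of $N$ disjoint arcs contains at least $\delta_0N$ arcs that are $\frac12$-separated by some pair $(\alpha,\beta)$.
\end{proposition}

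\begin{proof}
\emph{Windows.} By Ramsey's theorem \cite{Ramsey} there is an $R$ such that every coloring of the triples of an $R$-element set with $16$ colors has a monochromatic subset of ten elements. One arc can always be dominated, so we may assume $N\ge R$. Form $\lfloor N/R\rfloor$ groups of $R$ consecutive members of the family, and put a cut just before each arc. In each group, color a triple of cuts $x<y<z$ by recording, for each $\Phi\in\{W,H,A,B\}$, whether $\Phi(x,y)\le\Phi(y,z)$. We obtain cuts $z_0<\cdots<z_9$ for which each $\Phi$ either \emph{rises}, meaning that $\Phi(x,y)\le\Phi(y,z)$ for all triples among them, or \emph{falls}, meaning that the reverse inequality holds for all triples. Call these ten cuts a \emph{window}. We keep only the windows of the most frequent color and number them $1,\ldots,N'$ from left to right, where $N'\ge\lfloor N/R\rfloor/16$. Each interval $(z_t,z_{t+1})$ contains an arc of the family. In each window we fix two such arcs, $J_1\subset(z_3,z_4)$ and $J_2\subset(z_6,z_7)$, and call them its \emph{candidates}.

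The rest of the proof uses only \eqref{eq:slack} and the positivity of the weights, so two symmetries are available. Reversing the line exchanges $A$ with $B$ and rising with falling. Exchanging the roles of vertices and edges transposes $S$ and exchanges $W$ with $H$ and $A$ with $B$. Neither affects the conclusion. We may therefore assume one of the following:
\begin{center}
Case 1: $W$ and $H$ rise.\qquad Case 2: $W$ falls, and $H$ and $B$ rise.
\end{center}
Indeed, if $W$ and $H$ both fall, we reverse the line. Otherwise, outside Case~1, the second symmetry lets us assume that $W$ falls and $H$ rises. If $B$ then falls, applying both symmetries leads to Case~2.

\emph{Reduction to one scale per window.} For each window we will define numbers $0<u_0\le u_1\le u_2$, and positive numbers $X_i,Y_j,\kappa_j$ for the vertices and edges of its candidates. Write $U_a$ for the number $u_2$ of window $a$, and put $M_{a,a'}=\max(U_a,\ldots,U_{a'-1})$ for $a<a'$. These numbers will have two properties.
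\begin{enumerate}
\item[(a)] If $i,j\in J_q$, then $X_i,Y_j\in[u_{q-1},u_q]$ and $S_{ij}\le\kappa_j(X_i+Y_j)$.
\item[(b)] If $J,J'$ are candidates of windows $a<a'$ and $M=M_{a,a'}$, then
\[
\bigl(S_{ij}-\kappa_j(M+X_i)\bigr)_{i\in J',\,j\in J}\quad\text{and}\quad
\bigl(S_{ij}-\kappa_j(M+Y_j)\bigr)_{i\in J,\,j\in J'}
\]
have nonnegative rank at most three.
\end{enumerate}
In checking (b) we write $z_t$ for the cuts of window $a$ and $z_t'$ for those of window $a'$.

In Case 1, put $P_t=W(z_0,z_t)H(z_0,z_t)$ and
\[
u_q=P_{3q+1},\qquad \kappa_j=1,\qquad X_i=A(z_0,i),\qquad Y_j=B(z_0,j).
\]
For $1\le t\le7$ we have $A(z_t,z_{t+2})\ge W(z_t,z_{t+1})H(z_{t+1},z_{t+2})\ge P_t$, and in the same way $B(z_t,z_{t+2})\ge P_t$. Taking $t=3q-2$ gives the lower bounds on $X_i$ and $Y_j$ in (a). The upper bounds follow from $A+B=WH$, and the bound on $S_{ij}$ from \eqref{eq:slack}. Taking $t=7$ in each of the windows $a,\ldots,a'-1$ gives $A(j,z_0')\ge M$ and $B(i,z_0')\ge M$ for $i,j\in J$. By \eqref{eq:split}, the two matrices in (b) are
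\[
[A(j,z_0')-M]+W(j,z_0')H(z_0',i)\quad\text{and}\quad[B(i,z_0')-M]+H(i,z_0')W(z_0',j),
\]
which proves (b).

In Case 2, put
\[
u_q=H(z_0,z_{3q+2}),\qquad\kappa_j=W(j,z_8),\qquad X_i=H(z_0,i),\qquad Y_j=B(z_0,j)/\kappa_j .
\]
Let $i,j\in J_q$. Clearly $X_i\in[u_{q-1},u_q]$. Since $W$ falls,
\begin{equation}\label{eq:kappa}
W(z_{3q-1},z_{3q})\ge W(z_{3q},z_8)\ge\kappa_j ,
\end{equation}
and so $B(z_0,j)\ge H(z_0,z_{3q-1})W(z_{3q-1},z_{3q})\ge u_{q-1}\kappa_j$. Since $B$ rises,
\[
B(z_0,j)\le B(z_0,z_{3q+1})\le B(z_{3q+1},z_{3q+2})\le (WH)(z_{3q+1},z_{3q+2})\le\kappa_ju_q .
\]
Moreover $S_{ij}\le W(j,i)H(j,i)\le\kappa_jX_i$ if $j<i$, and $S_{ij}\le\kappa_jY_j$ if $i<j$. This proves (a). Since $H$ rises, $H(z_8,z_9)\ge u_2$ in every window, and hence $H(z_8,z_0')\ge M$. By \eqref{eq:split}, the two matrices in (b) are
\begin{gather*}
A(j,z_8)+\kappa_j[H(z_8,z_0')-M]+A(z_8,i),\\
B(i,z_0')+[H(i,z_0')W(z_0',j)-M\kappa_j].
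\end{gather*}
The first is a sum of three nonnegative matrices of rank at most one. In the second, $H(i,z_0')\ge M$, and $W(z_0',j)\ge\kappa_j$ by \eqref{eq:kappa}, so \eqref{eq:two} applies. This proves (b).

\emph{Choice of $\alpha$ and $\beta$.} For a window $a'$ let
\[
\mathcal F_{a'}=\{U_{a'}\}\cup\{M_{a,a'} : a<a',\ M_{a,a'}<U_{a'}\}.
\]
Every element of $\mathcal F_{a'}$ other than $U_{a'}$ equals $U_c$ for some $c$ such that $a'$ is the first index after $c$ with $U_{a'}>U_c$. Each $c$ arises in this way for at most one $a'$. Hence $\sum_{a'}(|\mathcal F_{a'}|-1)\le N'$, and at least $N'/2$ windows have $|\mathcal F_{a'}|\le2$. We choose one candidate from each of these windows.

Put $\varphi(Z,f)=(Z+f)/\sqrt f$. For fixed $Z>0$, this is an increasing function of $|\log(Z/f)|$. As $Z$ varies, the element of a set $\{f_1,f_2\}$ that minimizes $\varphi(Z,\cdot)$ changes only at $\sqrt{f_1f_2}$, and this point is not interior to both $[u_0,u_1]$ and $[u_1,u_2]$. So each of our windows $a$ has a candidate $J_q$ and an element $f_a\in\mathcal F_a$ that minimizes $\varphi(Z,\cdot)$ over $\mathcal F_a$ for all $Z\in[u_{q-1},u_q]$. We choose this candidate and define on it
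\[
\alpha_i=\varphi(X_i,f_a),\qquad\beta_j=\kappa_j\varphi(Y_j,f_a).
\]
Then $\alpha_i\beta_j\ge\kappa_j(X_i+Y_j)\ge S_{ij}$, so each chosen arc is dominated.

Finally, take chosen arcs from windows $a<a'$ and let $M=M_{a,a'}$. If $Z$ is one of the values $X_i,Y_j$ of the first arc, and $Z'$ is one of the second, then
\[
\varphi(Z,f_a)\le\varphi(Z,U_a)\le2\sqrt M,\qquad \varphi(Z',f_{a'})\le\varphi(Z',M)=\frac{M+Z'}{\sqrt M}.
\]
The second estimate holds because either $M\in\mathcal F_{a'}$ or $Z'\le U_{a'}\le M$. By \eqref{eq:two}, the matrices $\kappa_j(M+X_i)-\frac12\alpha_i\beta_j$ and $\kappa_j(M+Y_j)-\frac12\alpha_i\beta_j$, on the index sets in (b), have nonnegative rank at most two. Adding them to the matrices in (b) completes the proof.
\end{proof}

We next show that domination improves on most short subarcs. The first part is the usual argument with a basis of maximal volume.

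\begin{lemma}\label{lem:gain}
Suppose $(\alpha,\beta)$ dominates an arc $I$ of length at least three.
\begin{enumerate}
\item There are $x_i\in[0,1]^3$ and $y_j\in[-1,1]^3$ with $S_{ij}=\alpha_i\beta_j\langle x_i,y_j\rangle$ for $i,j\in I$.
\item For any disjoint arcs $J_1,\ldots,J_N\subseteq I$ there are $\mu_t\ge0$ with $\sum_t\mu_t\le18$ such that $S_{ij}\le\mu_t\alpha_i\beta_j$ for $i,j\in J_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
No three edge lines are concurrent or parallel, so the functions $\ell_j/\beta_j$, $j\in I$, span the affine functions on $\RR^2$. Choose three of them, $\phi_1,\phi_2,\phi_3$, whose determinant has the largest absolute value. By Cramer's rule, $\ell_j/\beta_j=\sum_ry_j^r\phi_r$ with $|y_j^r|\le1$. Setting $x_i^r=\phi_r(p_i)/\alpha_i$ gives (1).

Let $\phi=\phi_1+\phi_2+\phi_3$, so that $0<\phi(p_i)\le3\alpha_i$, and put $\hat x_i^r=\phi_r(p_i)/\phi(p_i)\in[0,1]$. For every $\lambda$, the affine function $\phi_r-\lambda\phi$ changes sign at most twice along the chain. Hence the sequence $(\hat x^r_i)_{i\in I}$ has total variation at most two. Let $\mu_t$ be three times the sum, over $r$, of its variation on $J_t$. An edge $j\in J_t$ has an endpoint $k\in J_t$, and $\langle\hat x_k,y_j\rangle=0$. Therefore $S_{ij}=\phi(p_i)\beta_j\langle\hat x_i-\hat x_k,y_j\rangle\le\mu_t\alpha_i\beta_j$ for $i\in J_t$.
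\end{proof}

Combining the two results gives a statement that can be iterated.

\begin{proposition}\label{prop:refine}
For every $\Lambda\ge1$ there are $\delta>0$ and $b_0$ with the following property. Let $b\ge b_0$ and $s\ge3$, and suppose $(\alpha,\beta)$ dominates an arc $I$ of length $bs$. Then $I$ contains at least $\delta b$ disjoint arcs of length $s$ that are $\Lambda$-separated by a pair $(\alpha',\beta')$ with
\[
\alpha_i'\le\frac{\alpha_i}{2b^{2/3}},\qquad\beta_j'\le\beta_j .
\]
\end{proposition}

\begin{proof}
Implied constants in this proof depend on $\Lambda$. Let $K=\lceil36\Lambda\rceil$, and take $\lfloor b/K\rfloor$ disjoint arcs of length $Ks$ in $I$. By Proposition~\ref{prop:separate}, some pair $(\alpha^\circ,\beta')$ $\frac12$-separates $\Omega(b)$ of them. By Lemma~\ref{lem:gain}, each of these contains an arc of length $s$ on which $S_{ij}\le(18/K)\alpha_i^\circ\beta_j'$. With $\alpha'=\alpha^\circ/(2\Lambda)$, the pair $(\alpha',\beta')$ $\Lambda$-separates these shorter arcs.

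For each shorter arc $J$ put $\rho_J=\max_{i\in J}\alpha_i'/\alpha_i$ and $\sigma_J=\max_{j\in J}\beta_j'/\beta_j$. Separation gives, for $J\ne J'$,
\begin{equation}\label{eq:rhosigma}
\rho_J\sigma_{J'}\le\max_{i\in J,\,j\in J'}\frac{S_{ij}}{\alpha_i\beta_j}\le1 .
\end{equation}
Group the arcs into $N=\Omega(b)$ consecutive pairs, and let $\eta=36/N$, which is less than one for large $b$. Apply Lemma~\ref{lem:gain} to $(\alpha,\beta)$ and the smallest arcs containing the pairs. By \eqref{eq:rhosigma}, at least half of the pairs $J,J'$ satisfy $\rho_J\sigma_{J'}\le\eta$ and $\rho_{J'}\sigma_J\le\eta$. Each such pair has a member with $\rho_J\sigma_J\le\eta$, and we keep only these members.

We may replace $(\alpha',\beta')$ by $(\lambda\alpha',\beta'/\lambda)$ for any $\lambda>0$. So assume that the largest $\rho_J$ equals one, in which case every $\sigma_J$ is at most one. Sort the arcs into four classes according to the position of $\rho_J$ relative to $\eta^{1/4}$, $\eta^{1/2}$ and $\eta^{3/4}$. Since $\sigma_J\le\min(1,\eta/\rho_J)$, in each class $(\max\rho_J)(\max\sigma_J)\le\eta^{3/4}=O(b^{-3/4})$. For large $b$ this is at most $1/(2b^{2/3})$. Keep the largest class and rescale once more.
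\end{proof}

\section{The Sharp Upper Bound on Nonnegative Rank of Polygons}

As in \cite{Shitov2}, it is enough to handle a large set of vertices and then repeat. We record this reduction for both ranks at once. Let $\rankstar$ denote either of them, and let $T(v)$ be the largest value of $\rankstar$ on nonnegative matrices of rank at most three with at most $v$ rows (equivalently, at most $v$ columns).

For $v\ge3$, the value $T(v)$ is attained by a polygon with at most $v$ vertices \cite{GRT,Shitov1}. Indeed, after deleting zero rows and rescaling the others, a nonnegative matrix of rank three has entries $\psi_j(q_i)$, where the $q_i$ are points in the plane and the $\psi_j$ are affine functions. It is then obtained from the slack matrix of $\conv(q_i)$ by multiplying on both sides by nonnegative matrices. Matrices of smaller rank have nonnegative rank at most two.

\begin{lemma}\label{lem:recursion}
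Let $c,\gamma,\varepsilon\in(0,1)$ and $C>0$. Suppose that for all large $m$, every chain with $m$ edges has at most $m^{1-\varepsilon}$ disjoint arcs, of total length at least $cm$, whose vertices and edges index a submatrix of $S$ with $\rankstar\le Cm^\gamma$. Then $T(v)=O(v^\gamma)$.
\end{lemma}

\begin{proof}
Let $P$ be a $v$-gon with $v$ large. After a rotation, its lower boundary is a chain with $m\ge v/2$ edges. Let $X$ be the set of vertices of the arcs given by the hypothesis. All but at most $v^{1-\varepsilon}$ edges of $\conv(X)$ are edges of these arcs, so $\rankstar(\conv(X))\le Cv^\gamma+T(v^{1-\varepsilon})$. Each edge inequality of $P$ is a nonnegative combination of those of $\conv(X)$. So the same bound holds for the rows of the slack matrix of $P$ indexed by $X$, and
\[
\rankstar(P)\le Cv^\gamma+T(v^{1-\varepsilon})+T((1-c/2)v).
\]
There are $c'>0$ and $v_0$ such that, for $v\ge v_0$, this inequality holds and $v^{-\varepsilon\gamma}+(1-c/2)^\gamma\le1-c'$. Induction now gives $T(v)\le\max(v_0,C/c')\,v^\gamma$.
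\end{proof}

The factorization below follows Kwan, Sauermann and Zhao \cite{KSZ}, and is related to Shitov's gluing of three-dimensional extensions \cite{Shitov2}. It uses one rank one matrix for each position in an arc, and leaves a remainder of bounded nonnegative rank on each arc. The new ingredient is that Proposition~\ref{prop:refine} supplies suitable row scalings for an arbitrary polygon.

\begin{theorem}\label{thm:lp}
Every $v$-gon has nonnegative rank $O(v^{1/2})$.
\end{theorem}

\begin{proof}
Take a chain with $m$ edges and let $b=\lfloor\sqrt m\rfloor$. Any arc is dominated by a pair of large constants. So Proposition~\ref{prop:refine} gives between $\delta b$ and $b$ arcs of length $b$ that are $1$-separated by a pair $(\alpha,\beta)$. Restrict $S$ to their vertices and edges. By Lemma~\ref{lem:recursion}, it suffices to show that $\rankplus(S)\le4b$.

For a vertex $i$ and one of the arcs $J$, let $i^J$ be the vertex that has the same position in $J$ as $i$ has in its own arc. Put $\lambda_{iJ}=\alpha_i/\alpha_{i^J}$, and define $M_{ij}=\lambda_{iJ}\,\ell_j(p_{i^J})$ for $j\in J$. Rows of $M$ with the same position are proportional, so $\rankplus(M)\le b$.

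Fix $J$. Let $L$ and $R$ be the functions $\ell_j$ of its first and last edges, and let $\Gamma$ be the signed height above the chord joining the outer endpoints of these two edges. Every $\ell_j$ with $j\in J$ is a nonnegative combination of $L$, $R$ and $\Gamma$. To see this, evaluate at the two ends of the chord, where $\ell_j\ge0$, and at the point $L=R=0$, where $\ell_j\le0$ and $\Gamma<0$. Thus the columns of $S-M$ indexed by $J$ are nonnegative combinations of the three vectors
\[
\bigl(\phi(p_i)-\lambda_{iJ}\,\phi(p_{i^J})\bigr)_i,\qquad\phi\in\{L,R,\Gamma\}.
\]
These vectors vanish for $i\in J$. For $i\notin J$ we have $\Gamma(p_i)\ge0\ge\Gamma(p_{i^J})$, and also $\lambda_{iJ}\,\ell_j(p_{i^J})\le\alpha_i\beta_j\le\ell_j(p_i)$ for every $j\in J$. So all three vectors are nonnegative, and $\rankplus(S-M)\le3b$.
\end{proof}

\section{The Sharp Upper Bound on PSD Rank of Polygons}

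To gain another square root, we use the fact that a small perturbation of a constant matrix with $k^2$ rows has psd rank $O(k)$. A saving of the same order for the nonequality matrix appears in \cite{LWW}. We need a version that preserves zeros.

\begin{lemma}\label{lem:compress}
Let $Q$ and $\Delta$ be matrices with $|\Delta_{ij}|\le Q_{ij}$. Suppose the rows fall into at most $k^2$ classes, and the entries of $Q$ and $\Delta$ depend on the row only through its class. Then $\rankpsd(\sqrt k\,Q+\Delta)\le2k\,\rankpsd(Q)$. The same holds for columns.
\end{lemma}

\begin{proof}
Put $\theta_{ij}=\Delta_{ij}/Q_{ij}$, with $0/0=0$. It suffices to show that $(\sqrt k+\theta_{ij})$ has psd rank at most $2k$. Label the classes by pairs $(s,t)\in[k]^2$, and arrange column $j$ of $\theta$ as a $k\times k$ matrix $\Theta$, with zeros for unused labels. Let $\mathbf e_s$ be the standard unit vectors of $\RR^k$. To class $(s,t)$ assign $aa^T$, where $a=(\mathbf e_s,\mathbf e_t)\in\RR^{2k}$. To column $j$ assign the matrix of the quadratic form
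\[
(\xi,\zeta)\ \longmapsto\ \frac1{2\sqrt k}\Bigl(\|\sqrt k\,\xi+\Theta\zeta\|^2+\sum_{t=1}^k\bigl(k-\|\Theta\mathbf e_t\|^2\bigr)\zeta_t^2\Bigr).
\]
This form is psd because $\|\Theta\mathbf e_t\|^2\le k$, and its value at $a$ is $\sqrt k+\Theta_{st}$.
\end{proof}

Fix an integer $b\ge2$ and put $g=b^{2/3}$. In the next two lemmas, each row $i$ and each column $j$ has an \emph{address}, $u(i)$ or $u(j)$, which is a word in $[b]^\tau$ with $0\le\tau\le192$. The numerical constants have not been optimized. Define a weighted Hamming distance by
\[
(G_\tau)_{ij}=\sum_{\sigma\,:\,u(i)_\sigma\ne u(j)_\sigma}g^{\tau-\sigma}.
\]
Each letter contributes a matrix with at most $b$ distinct rows, so $\rankplus(G_\tau)=O(b)$. The following lemma says that $G_\tau$ can absorb the differences of an arbitrary bounded table, at a cost equal to the fourth root of the size of the table.

\begin{lemma}\label{lem:table}
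Let $e\in\{48,50\}$, and suppose each row also has a color $c(i)\in[b^{4e-192}]$. Let $d(u,c)\in[0,1]$ be arbitrary, and put $\Delta_{ij}=d(u(i),c(i))-d(u(j),c(i))$. Then for any $x_i,y_j\in[-1,1]$,
\[
\rankpsd\bigl((G_\tau)_{ij}+x_iy_j\Delta_{ij}\bigr)=O(b^e).
\]
\end{lemma}

\begin{proof}
Write $G=G_\tau$ and $k=b^e$. We have
\begin{equation}\label{eq:signs}
G_{ij}+x_iy_j\Delta_{ij}=\sum_{s,t=\pm1}\frac{(1+sx_i)(1+ty_j)}4\,(G_{ij}+st\Delta_{ij}),
\end{equation}
and replacing $d$ by $1-d$ changes the sign of $\Delta$. So it suffices to treat $G+\Delta$. By prefixing a fixed word to all addresses we may assume $\tau=192$. Cut each address into three blocks, of $2e$, $e$ and $192-3e$ letters. Write $u(i)=(u^1,u^2,u^3)$, $u(j)=(\bar u^1,\bar u^2,\bar u^3)$ and $c=c(i)$. Then $\Delta=\Delta_1+\Delta_2+\Delta_3$, where
\begin{align*}
\Delta_1&=d(u^1,u^2,u^3,c)-d(\bar u^1,u^2,u^3,c),\\
\Delta_2&=d(\bar u^1,u^2,u^3,c)-d(\bar u^1,\bar u^2,u^3,c),\\
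\Delta_3&=d(\bar u^1,\bar u^2,u^3,c)-d(\bar u^1,\bar u^2,\bar u^3,c).
\end{align*}
The entries of $\Delta_t$ lie in $[-1,1]$ and vanish when $u^t=\bar u^t$.

For $t=1,2$ let $Q_t=\|u^t-\bar u^t\|^2$, regarding the blocks as integer vectors. Then $|\Delta_t|\le Q_t$ and $\rankpsd(Q_t)\le200$. The matrices $Q_1$ and $\Delta_1$ depend on the column only through $\bar u^1$. The matrices $Q_2$ and $\Delta_2$ depend on the row only through $(u^2,u^3,c)$. In both cases there are $k^2$ possible values, so $\sqrt k\,Q_t+\Delta_t$ has psd rank $O(k)$ by Lemma~\ref{lem:compress}.

Let $G'$ be the contribution of the third block to $G$. Then $G'+\Delta_3$ is nonnegative and depends on the row only through $(u^3,c)$, which takes $k$ values. So its psd rank is at most $k$. It remains to account for $G-G'-\sqrt k(Q_1+Q_2)$. Each letter of the first two blocks has weight at least $g^{42}=b^{28}\ge\sqrt k\,b^2$. Hence this remainder is a sum, over these letters, of nonnegative matrices with at most $b$ distinct rows.
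\end{proof}

As a consequence, factorizations of the diagonal blocks of a bounded matrix of small rank can be merged.

\begin{lemma}\label{lem:merge}
Let $M_{ij}=\langle x_i,y_j\rangle$ with $x_i,y_j\in[-1,1]^7$. Suppose that, for every address $u$, the block of $M$ with $u(i)=u(j)=u$ has nonnegative rank at most $11$. Then $\rankpsd(M+C_0G_\tau)=O(b^{48})$, where $C_0=14\cdot18^2$.
\end{lemma}

\begin{proof}
On each diagonal block write $M_{ij}=\langle\xi_i,\zeta_j\rangle$ with nonnegative $\xi_i,\zeta_j\in\RR^{11}$. The entries of $M$ are at most $7$, so we can scale the coordinates, block by block, to have $\xi_i\in[0,1]^{11}$ and $\zeta_j\in[0,7]^{11}$. Now define $M'_{ij}=\langle\xi_i,\zeta_j\rangle$ for all $i$ and $j$. Then $\rankplus(M')\le11$ and
\[
M_{ij}-M'_{ij}=7\langle\tilde x_i,\tilde y_j\rangle,\qquad\tilde x_i=(x_i,\xi_i),\quad\tilde y_j=\tfrac17(y_j,-\zeta_j),
\]
with $\tilde x_i,\tilde y_j\in[-1,1]^{18}$. Let $\Pi_u$ be the orthogonal projection onto the span of the vectors $\tilde x_i$ with $u(i)=u$. Since $M-M'$ vanishes on the diagonal blocks, $\Pi_{u(j)}\tilde y_j=0$. Therefore
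\[
M_{ij}-M'_{ij}=7\,\tilde x_i^T(\Pi_{u(i)}-\Pi_{u(j)})\tilde y_j .
\]
Apply Lemma~\ref{lem:table}, with $e=48$ and a single color, to each of the $18^2$ tables $u\mapsto(1+(\Pi_u)_{rr'})/2$, and add the results.
\end{proof}

\begin{theorem}\label{thm:psd}
Every $v$-gon has psd rank $O(v^{1/4})$.
\end{theorem}

\begin{proof}
Take a chain with $m$ edges, $m$ large. Let $b=\lfloor m^{1/200}\rfloor$ and $\Lambda=2C_0+3$. Start with one arc of length $b^{200}$, dominated by a pair of constants $(\alpha^0,\beta^0)$, and apply Proposition~\ref{prop:refine} for $192$ generations. This produces a tree of arcs. The arcs of level $\tau$ have length $b^{200-\tau}$ and are dominated by a pair $(\alpha^\tau,\beta^\tau)$. Each arc of level $\tau<192$ has between $\delta b$ and $b$ children. These are $\Lambda$-separated by $(\alpha^{\tau+1},\beta^{\tau+1})$, and
\begin{equation}\label{eq:decay}
\alpha_i^{\tau+1}\le\alpha_i^\tau/(2g),\qquad\beta_j^{\tau+1}\le\beta_j^\tau .
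\end{equation}
There are at most $b^{192}\le m^{0.96}$ leaves, and their total length is at least $\delta^{192}b^{200}=\Omega(m)$. From now on, all matrices are indexed by the vertices and edges of the leaves. By Lemma~\ref{lem:recursion}, it suffices to prove that $\rankpsd(S)=O(b^{50})$.

Number the children of each arc by distinct elements of $[b]$. Each row and column then has an address in $[b]^\tau$ that names its arc of level $\tau$, and we define $G_\tau$ using these addresses. Thus $G_0=0$ and $G_{\tau+1}=gG_\tau+N_\tau$, where $(N_\tau)_{ij}$ is one if the letters in position $\tau+1$ differ, and zero otherwise. Apply Lemma~\ref{lem:gain}(1) to every arc of level $\tau$ to obtain vectors $x_i^\tau$ and $y_j^\tau$, and put
\[
(D_\tau)_{ij}=\alpha_i^\tau\beta_j^\tau,\qquad(V_\tau)_{ij}=\alpha_i^\tau\beta_j^\tau\langle x_i^\tau,y_j^\tau\rangle,\qquad F_\tau=V_\tau+2C_0\,D_\tau\circ G_\tau
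\]
for all $i$ and $j$. The matrix $V_\tau$ agrees with $S$ whenever $i$ and $j$ lie in the same arc of level $\tau$. In particular $F_0=S$, so
\[
S=\sum_{\tau=0}^{191}(F_\tau-F_{\tau+1})+F_{192}.
\]
We show that each summand has psd rank $O(b^{50})$.

For $\tau<192$ let $M=V_\tau-V_{\tau+1}-2C_0\,D_{\tau+1}\circ N_\tau$. Then
\[
F_\tau-F_{\tau+1}=(M+C_0\,D_\tau\circ G_\tau)+C_0\,(D_\tau-2gD_{\tau+1})\circ G_\tau .
\]
The last term has nonnegative rank $O(b)$, by \eqref{eq:two} and \eqref{eq:decay}. Cut the first term into $b^2$ submatrices by fixing the letters in position $\tau+1$ of the row and of the column. On each submatrix $N_\tau$ is constant. So by \eqref{eq:decay}, once $g\ge C_0$, the quotient $M_{ij}/(\alpha_i^\tau\beta_j^\tau)$ is an inner product of vectors in $[-1,1]^7$.

Consider a diagonal block of such a submatrix, that is, the rows and columns lying in one arc of level $\tau$. If the two fixed letters agree, then $V_\tau=V_{\tau+1}=S$ on this block, and $M=0$. If they differ, then the rows and the columns come from two distinct children of that arc, and
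\[
M=(S-\Lambda D_{\tau+1})+(3D_{\tau+1}-V_{\tau+1}).
\]
The first part has nonnegative rank at most five, by separation. The second has nonnegative rank at most six, because $1-xy=\frac12(1-x)(1+y)+\frac12(1+x)(1-y)$. Lemma~\ref{lem:merge}, followed by a rescaling of rows and columns, shows that each submatrix of $M+C_0\,D_\tau\circ G_\tau$ has psd rank $O(b^{48})$. Summing over the $b^2$ submatrices gives $O(b^{50})$.

It remains to treat $F_{192}$. Drop the index $192$ and rescale, so that the entries become $\langle x_i,y_j\rangle+2C_0G_{ij}$. Color each vertex by its position $c(i)\in[b^8]$ in its leaf. Let $x(u,c)\in[0,1]^3$ be the vector of the vertex of color $c$ in the leaf with address $u$, and let it be zero if there is no such leaf. Then
\[
\langle x_i,y_j\rangle=\langle x(u(j),c(i)),y_j\rangle+\langle x(u(i),c(i))-x(u(j),c(i)),\,y_j\rangle .
\]
The first term on the right is a rescaled entry of $S$ within the leaf of $j$. So it is nonnegative, and it defines a matrix with at most $b^8$ distinct rows. The second term plus $3G$ has psd rank $O(b^{50})$, by Lemma~\ref{lem:table} with $e=50$ applied to each coordinate. The remainder $(2C_0-3)G$ has nonnegative rank $O(b)$.
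\end{proof}

Lemma~\ref{lem:recursion} bounds $T(v)$, so we have also proved the following. Both bounds are optimal up to a constant factor, by the results on generic polygons in \cite{FRT,GRT}.

\begin{corollary}\label{cor:rank3}
A nonnegative $p\times q$ matrix of rank at most three has psd rank $O(\min\{p,q\}^{1/4})$ and nonnegative rank $O(\min\{p,q\}^{1/2})$.
\end{corollary}

\section{Generic Polytopes of Small PSD Rank}

We now turn to arbitrary dimension. Every $n$-dimensional polytope has psd rank at least $n+1$ \cite[Proposition~3.2]{GRT2013}, and a generic one with $v$ vertices has psd rank at least $(nv)^{1/4}$ \cite[Theorem~2.1]{GRT}. The next theorem shows that, up to a constant factor, genericity implies nothing more.

\begin{theorem}\label{thm:generic}
For $n\ge2$ and $v>n$, the least psd rank of a generic $n$-dimensional polytope with $v$ vertices is $\Theta(n+(nv)^{1/4})$, with absolute implied constants.
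\end{theorem}

\begin{proof}
Only the upper bound needs proof, and it is trivial for $v\le2n$. Adding a vertex just beyond a facet raises the psd rank by at most one \cite[Lemma~3.1]{GRT}, and the new vertex can be chosen so that the polytope stays generic. So we may assume that $m=v-2(n-2)$ is even and at least four.

Take an $m$-gon with the origin in its interior, with vertices $q_1,\ldots,q_m$ in cyclic order and slack matrix $S_{ij}=1-\langle a_j,q_i\rangle$. Let $k=\lceil(nm)^{1/4}\rceil$, and give the vertices distinct labels $(s_i,t_i)\in[\lceil m/k^2\rceil]\times[k^2]$. For a vertex $i$ and an edge $j$, let $(s',t')$ be the label of the endpoint of $j$ whose index has the same parity as $i$, and put
\[
N_{ij}=(s_i-s')^2+(t_i-t')^2 .
\]

We first claim that $\rankpsd(S-\eta N)=O(m^{1/4})$ for some $\eta>0$. For $\xi\in\RR^m$ define $S[\xi]_{ij}=\xi_i-\psi_j(q_i)$, where $\psi_j$ is the linear function on $\RR^2$ that agrees with $\xi$ at both ends of edge $j$. The matrix $S[\xi]$ depends linearly on $\xi$, has rank at most three, and vanishes wherever $S=S[1]$ does. Let $\xi^1,\ldots,\xi^{10}$ be the products of the two parity indicators with $1,s_i,t_i,s_i^2,t_i^2$. For small $\lambda>0$, the twenty matrices $S\pm\lambda S[\xi^r]=S[1\pm\lambda\xi^r]$ are nonnegative, and so have psd rank $O(m^{1/4})$ by Corollary~\ref{cor:rank3}. Column $j$ of $N$ is a linear combination of the $\xi^r$ that vanishes at both ends of edge $j$. It is therefore the same combination of the $j$th columns of the matrices $S[\xi^r]$. For small $\eta$, every column of $S-\eta N$ is then a convex combination of columns of the twenty matrices, which proves the claim.

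Let $P_0\subset\RR^n$ be the convex hull of the polygon, placed in the first two coordinates, and the points $\pm\mathbf e_3,\ldots,\pm\mathbf e_n$. It is a simplicial polytope with $v$ vertices. Each facet $F$ has an inequality $\langle a_F,x\rangle\le1$ with $a_F=(a_j,\pm1,\ldots,\pm1)$ for some edge $j$. Let $P$ be a generic polytope obtained by a small perturbation of the vertices. It has the same combinatorial type, with vertices $\tilde q_i$ close to $q_i$ and normals $\tilde a_F$ close to $a_F$. The $2(n-2)$ other vertices contribute at most $2(n-2)$ to the psd rank. The slack of $\tilde q_i$ in the facet $F$ is
\[
S_{ij}+\langle a_F-\tilde a_F,\tilde q_i\rangle+\langle a_F,q_i-\tilde q_i\rangle=S_{ij}+\langle x_i,y_F\rangle ,
\]
where, after scaling, $x_i\in[-\frac12,\frac12]^{2n}$ and $y_F\in[-\varepsilon,\varepsilon]^{2n}$. Here $\varepsilon$ can be made arbitrarily small by taking $P$ close to $P_0$. By the claim, it remains to bound the psd rank of $(\eta N_{ij}+\langle x_i,y_F\rangle)$.

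We treat the two parities of $i$ separately, so that $(s',t')$ depends only on $F$. Write $x(s,t)$ for the vector $x_i$ of the vertex with label $(s,t)$, or zero if the label is unused. The vertex with label $(s',t')$ lies on $F$, so $\langle x(s',t'),y_F\rangle=0$. The entry in the row with label $(s,t)$ is therefore the sum of
\begin{gather*}
\eta(t-t')^2+\langle x(s',t)-x(s',t'),y_F\rangle\quad\text{and}\\
\eta(s-s')^2+\langle x(s,t)-x(s',t),y_F\rangle .
\end{gather*}
The first matrix depends on the row only through $t\in[k^2]$. For small $\varepsilon$, Lemma~\ref{lem:compress} with $Q=\eta(t-t')^2/\sqrt k$ shows that it has psd rank at most $4k$. Each column of the second is a convex combination of the $4n$ vectors
\[
\eta(s-s')^2\pm2n\varepsilon\bigl(x^r(s,t)-x^r(s',t)\bigr),\qquad r\in[2n].
\]
As $s'$ varies, there are at most $4n\lceil m/k^2\rceil\le4k^2+4n$ such vectors. For small $\varepsilon$, the column version of Lemma~\ref{lem:compress} shows that they form a matrix of psd rank $O(k+\sqrt n)$. Altogether, $\rankpsd(P)=O(n+k)$.
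\end{proof}

Our constants are very large, because of Ramsey's theorem and the $192$ levels in Section~4, so the results say nothing new about small polygons; for those see \cite{Bhardwaj,GRT}. In dimension $n\ge3$, Theorem~\ref{thm:generic} determines the least psd rank of a generic polytope but not the largest. The conjecture of \cite{KSZ} remains open in these dimensions, and so does its psd analog, which asks whether every polytope of fixed dimension with $v$ vertices has psd rank $O(v^{1/4})$.

\end{document}
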